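# Local Ergodicity of Semi-Dispersing Billiards Without the Ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** A semi-dispersing billiard describes a point particle bouncing among convex, but not necessarily strictly convex, scatterers. We prove that, for smooth scatterers with non-degenerate corners in any dimension, every sufficient phase point has a neighbourhood contained (mod 0) in one ergodic component. Neither the Chernov–Sinai Ansatz nor algebraicity of the scatterers is assumed. As applications, positively curved obstacles make the billiard in any convex polytope ergodic, and a planar semi-dispersing table with finitely many flat and curved pieces is ergodic unless it is a polygon.

## 1. Introduction

Proofs of ergodicity for hyperbolic billiards usually pass through a local statement: a hyperbolic phase point has a neighbourhood on which invariant functions are constant. We first recall under what hypotheses this is known.

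In 1970 Ya. G. Sinai [Sin(1970)] proved it for planar dispersing billiards. In 1987 Sinai and N. I. Chernov [S-Ch(1987)] extended it to semi-dispersing billiards of any dimension; see also [K-S-Sz(1990)] and [L-W(1995)]. Their theorem carries a global assumption, the *Chernov–Sinai Ansatz*: almost every orbit issuing from a singularity, with respect to the measure on the singularity manifold, must be hyperbolic. In 2002 P. Bálint, Chernov, D. Szász and I. P. Tóth [B-Ch-Sz-T(2002)] found that in dimension at least three the singularities are less regular than the proof required. They repaired it for *algebraic* scatterers. For strictly dispersing tables, a growth hypothesis can replace algebraicity [B-B-T(2008)].

Chernov and N. Simányi [Ch-Sim(2010)] removed the Ansatz in dimension two. They left open the higher-dimensional case, and also the question whether every non-polygonal planar semi-dispersing billiard is ergodic. The preprint [Sim(2010)] states an Ansatz-free theorem in all dimensions for algebraic boundaries. We know of no published version of it, and the later solution of the hard ball problem [Sim(2013)] proceeds by verifying the Ansatz. Here we remove the Ansatz and algebraicity together, by a different method.

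### 1.1. The tables

Let $\{O_i\}$ be a locally finite family of open convex subsets of $\mathbb R^d$, $d\ge2$, with $C^\infty$ boundaries. Suppose that it is invariant under a discrete, possibly trivial, group $\mathcal L$ of translations, and that $\mathbf Q=(\mathbb R^d\setminus\bigcup O_i)/\mathcal L$ is compact. The scatterers may be unbounded, and their curvature may degenerate in any way. Our standing assumption concerns the corners.

**(A)** At every point of $\partial\mathbf Q$, the outer unit normals of the scatterers through that point are pairwise distinct and lie in an open half-space.

The billiard flow $S^t$ acts on $\mathbf M=\mathbf Q\times\mathbb S^{d-1}$ and preserves $d\mu=dx\,dv$. Sufficient (geometrically hyperbolic) points are defined in subsection 2.3.

**Theorem 1.** *Every sufficient point has a neighbourhood on which each invariant measurable function is almost everywhere constant.*

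**Corollary.** *The ergodic components in the set of sufficient points are open (mod 0). If $\Gamma$ is a connected, relatively open, corner-free part of $\partial\mathbf Q$ with positive principal curvatures, then the trajectories that hit $\Gamma$ form one ergodic component.*

For the second assertion, note that a point just before a non-tangential collision with $\Gamma$ is sufficient, and that these collisions form a connected set. The first assertion describes all ergodic components when almost every point is sufficient, as happens for the transverse cylindric billiards of [Sim(2002)] that satisfy (A).

**Theorem 2.** *The billiard flow is ergodic in each of the following cases.*

*(a) $d=2$, the interior of $\mathbf Q$ is connected, and the curvature of $\partial\mathbf Q$ is not identically zero and vanishes only on finitely many segments and points.*

*(b) $d\ge2$, and $\mathbf Q$ is an arbitrary convex polytope from whose interior finitely many (at least one) disjoint, smooth convex bodies with positive principal curvatures have been removed.*

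Part (a), with Remark 5.5, answers the planar question of [Ch-Sim(2010)]. Related recent results are the ergodicity of irrational triangles [O(2026)] and of nonpositively curved surfaces of negative Euler characteristic [RH-RH-W(2026)].

### Plan of the paper

Section 2 collects the tools. We then show that the distributional derivative of an invariant function vanishes near a sufficient point.

**Step 1 (Section 3).** We split a test vector field into finite-time stable and unstable parts. Their divergences turn out to have an integrable majorant independent of the time horizon.

**Step 2 (Section 4).** Integration by parts shows that an invariant function has bounded variation, with derivative carried by the singularity manifolds. Transversality then forces this derivative to vanish.

Section 5 proves Theorem 2. Splitting a vector field and integrating by parts is familiar from linear response theory [R(1997)]. Counting returns to the base neighbourhood comes from the tail bound of [S-Ch(1987)]. That only singular orbits visiting this neighbourhood should matter is an observation of [Ch-Sim(2010)].

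## 2. Prerequisites

Constants implied by $\lesssim$ may depend on the table and on the neighbourhood fixed in 2.3, but never on the parameters $T$ and $\varepsilon$.

### 2.1. Collisions

Let $\varrho_i$ be the signed distance from $\partial O_i$, positive outside $O_i$. It is convex, and smooth near $\partial O_i$. At a collision point $q\in\partial O_i$ with incoming velocity $v$ we drop the index and write
$$n=\nabla\varrho(q),\qquad H=\nabla^2\varrho(q)\ge0,\qquad c=-\langle v,n\rangle .$$
The collision is *singular* if $c=0$ or if $q$ lies on two scatterers. A trajectory segment without singular collisions is *regular*. Almost every trajectory is regular, and the collision map preserves $d\nu=c\,dq\,dv$.

By (A), near each boundary point one direction leads into all the scatterers through that point. Hence the distance from the intersection of any subfamily of them is $\lesssim$ the largest distance from its members. Under this non-degeneracy condition, [B-F-K(1998)] bounds uniformly the number of collisions of a trajectory segment in a small neighbourhood of the point. By compactness, there is $N$ such that any time interval of length $2$ contains at most $N$ collisions.

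Let $\ell(q)$ be the minimum of $1$ and the distance from $q$ to the other scatterers. Both free flights adjacent to a collision last at least $\ell$. Any two scatterers meet transversally in $\mathbf Q$, so
$$\operatorname{area}\{\ell\le s\}\lesssim s,\qquad \operatorname{vol}\{x\in\mathbf Q:\varrho_i,\varrho_j\le s\}\lesssim s^2\quad(i\ne j). \tag{2.1}$$
For a collision at time $t_m$, put $Z=\sum_{t_m\le t_j\le t_m+1}1/c_j$ and $\Lambda=(Z/\ell)^{1/2}$. The function $\ell^{-3/4}c^{-3/2}$ is $\nu$-integrable by (2.1). So is $Z^{3/2}$, by the bound $N$ and the invariance of $\nu$. Hölder's inequality gives
$$\Lambda/c\in L^1(\nu). \tag{2.2}$$

### 2.2. Jacobi fields

A tangent vector $(\xi,\eta)$ at $(x,v)$ is *transversal* if $\xi,\eta\perp v$. Along a regular segment we identify the spaces $v^\perp$ through the reflections. A transversal vector then evolves as $(J,J')$, where the Jacobi field $J$ is continuous and piecewise linear. At a collision $J'$ jumps by $KJ$, where
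$$K=2c\,\Pi^*H\Pi\ge0,\qquad \Pi\xi=\xi+\frac{\langle n,\xi\rangle}{c}v,\qquad \|\Pi\|\le\frac1c,\qquad\|K\|\lesssim\frac1c .$$
The energy of any continuous, piecewise smooth field on an interval $I$ is
$$\mathcal E_I(J)=\int_I|J'|^2dt+\sum_{t_m\in I}\langle K_mJ(t_m),J(t_m)\rangle .$$

Suppose that $S^{[-T,T]}z$ is regular and that $\pm T$ are not collision times. Let $\langle B^s(t)\xi,\xi\rangle$ be the minimum of $\mathcal E_{[t,T]}$ under the condition $J(t)=\xi$. Define $B^u(t)$ in the same way on $[-T,t]$.

The minimizers are the Jacobi fields with $J'(T)=0$ and $J'(-T)=0$, respectively. We call them *stable* and *unstable*. They satisfy $J'=-B^sJ$ and $J'=B^uJ$. On a free flight $(t_-,t_+)$ we have the usual relations
$$(B^u)'=-(B^u)^2,\quad (B^s)'=(B^s)^2,\quad 0\le B^u\le\frac1{t-t_-},\quad 0\le B^s\le\frac1{t_+-t}. \tag{2.3}$$
At a collision $B^u$ jumps by $K$ and $B^s$ by $-K$. We continue these objects beyond $\pm T$ as if there were no further collisions.

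Writing $B^u_T$ for $B^u(0)$, we have
$$B^u_{T_0}\le B^u_T\le B^u_{T_0}+1/T_0\qquad(T\ge T_0). \tag{2.4}$$
For the upper bound, multiply the minimizer on $[-T_0,0]$ by $1+t/T_0$ and extend it by zero. This adds $T_0^{-2}\int|J|^2\le|J(0)|^2/T_0$ to its energy.

### 2.3. Sufficiency and returns

**Definition 2.5.** An interior point $z_0$ of $\mathbf M$ is *sufficient* if there are $a,\kappa>0$ and a neighbourhood $U$ of $z_0$ such that
$$\mathcal E_{[-a,a]}(J)\ge\kappa|J(0)|^2$$
for all fields along all regular segments $S^{[-a,a]}z$ with $z\in U$.

If $z_0$ lies on a regular segment with no nonzero transversal neutral vector, this holds by continuity. That is the usual notion of sufficiency. At a singular point, the definition asks for sufficiency uniformly on the neighbouring branches.

Fix such a $U$, a small coordinate ball lying at distance at least $r\in(0,1]$ from $\partial\mathbf Q$. For a small $\beta>0$ set
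$$w(t)=w(z,t)=\exp\Big(-\beta\Big|\int_0^t1_U(S^sz)\,ds\Big|\Big).$$
Along each orbit, $\int_0^\infty1_U(S^{-t}y)\,w(S^{-t}y,t)\,dt\le1/\beta$. Invariance therefore gives, for nonnegative functions $h$ on $\mathbf M$ and $g$ on the collision space,
$$\int_U\int_0^\infty w(t)h(S^tz)\,dt\,d\mu\le\frac1\beta\int h\,d\mu,\qquad
\int_U\sum_{t_m>0}w(t_m)g(S^{t_m}z)\,d\mu\le\frac1\beta\int g\,d\nu. \tag{2.6}$$

From now on $z\in U$ and $T>a$. Each statement about positive times has a mirror image under time reversal.

**Lemma 2.7.** *If $\beta$ is small enough, every stable field $V$ satisfies*
$$|V(t)|^2+\mathcal E_{[t,T]}(V)\lesssim w(t)^2|V(0)|^2\qquad(0\le t\le T).$$

*Proof.* The function $e(t)=\mathcal E_{[t,T]}(V)=-\frac12(|V|^2)'$ is nonnegative and nonincreasing. If $S^sz\in U$ and $a+1\le s\le T-a$, then $e\ge\kappa|V(s)|^2$ before time $s-a$. Hence
$$|V(s-a-1)|^2\ge(1+2\kappa)|V(s)|^2 .$$
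Applying this to a maximal $(a+1)$-separated set of such visits bounds $|V(t)|$. Finally, $e(t)\le\frac12|V(t-1)|^2$ for $t\ge1$, and $e(0)\le|V(0)|^2/r$. ∎

## 3. Geometric and Algebraic Estimates

The operator $B^s+B^u$ is continuous in $t$ and is at least $\kappa$ at $t=0$. No nonzero field is therefore both stable and unstable, so the operator is invertible at all times. Put
$$G=(B^s+B^u)^{-1},\qquad P=B^uG,\qquad \gamma_m^2=\operatorname{tr}\big(G(t_m)K_mG(t_m)\big).$$

Let $Y=(\xi,\eta)$ be a smooth transversal vector field with compact support in $U$. It splits as $Y=Y^s_T+Y^u_T$ into the initial data of a stable and an unstable field. The position component of $Y^s_T$ is $G(0)(B^u_T\xi-\eta)$, so
$$|Y^s_T|\lesssim|B^u_T\xi-\eta|\lesssim|Y|. \tag{3.1}$$
Both parts are smooth on the open set of full measure where they are defined. Their divergences are always taken pointwise on this set.

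**Key Lemma 3.2.** *There is $\mathcal D\in L^1(U)$, depending on $Y$ but not on $T$, such that*
$$|\operatorname{div}Y^s_T|+|\operatorname{div}Y^u_T|\le\mathcal D\quad\text{almost everywhere.}$$

The difficulty is that $G$ becomes large along long, almost neutral stretches of an orbit. The first lemma controls this. For matrices, $|\cdot|$ denotes the Hilbert–Schmidt norm.

**Lemma 3.3.** *For $t>0$,*
$$\int_0^t|P|^2ds+\sum_{0<t_m\le t}\gamma_m^2\le\operatorname{tr}G(0)+3(d-1)t .$$
*On each free flight, $P$ varies by at most $\pi$ in operator norm.*

*Proof.* The matrix $P$ is similar to $G^{1/2}B^uG^{1/2}$, whose spectrum lies in $[0,1]$. On a flight, (2.3) gives
$$G'=P+P^*-I,\qquad P'=-B^uGB^s.$$
In particular $(\operatorname{tr}G)'\le d-1$. The function $F=\operatorname{tr}(GB^uG)$ lies between $0$ and $\operatorname{tr}G$, and jumps by $\gamma_m^2$ at $t_m$. Between collisions,
$$F'=|P|^2+2\operatorname{tr}P^2-2\operatorname{tr}P\ge|P|^2-2(d-1).$$
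Integration proves the first assertion. For the second, integrate
$$\|B^uGB^s\|\le\|B^u\|^{1/2}\|B^s\|^{1/2}\le\big((t-t_-)(t_+-t)\big)^{-1/2}.\qquad ∎$$

We now allow all speeds, so that the flow preserves the form $\omega((\xi,\eta),(\tilde\xi,\tilde\eta))=\langle\xi,\tilde\eta\rangle-\langle\eta,\tilde\xi\rangle$ on $\mathbb R^{2d}$. To a symplectic map $\Phi$ attach the trilinear form
$$C_\Phi(\zeta_1,\zeta_2,\zeta_3)=\omega\big(D^2\Phi(\zeta_1,\zeta_2),D\Phi\,\zeta_3\big).$$
Differentiating $\Phi^*\omega=\omega$ shows that it is symmetric. Write $C^\pm$ for the forms of $S^{\pm T}$. Free motion is linear, so the chain rule gives $C^+=\sum_{0<t_m<T}C_m$. Here $C_m$ is the form of the $m$-th collision, evaluated on the transported vectors.

Choose bases $e_i$ and $f_i$ of the stable and unstable fields with $\omega(e_i,f_j)=\delta_{ij}$. The sums below do not depend on this choice.

**Lemma 3.4.**
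$$\operatorname{div}Y^s=\sum_i\Big[\omega(\nabla_{e_i}Y,f_i)+C^+(Y^s,e_i,f_i)+C^-(Y^u,e_i,f_i)\Big].$$

*Proof.* The flow direction does not contribute to the divergence of a transversal field. Therefore
$$\operatorname{div}Y^s=\sum_i\big[\omega(\nabla_{e_i}Y^s,f_i)+\omega(e_i,\nabla_{f_i}Y^s)\big].$$
The velocity component of $DS^TY^s$ vanishes identically. Hence so does that of its derivative $DS^T\nabla_\zeta Y^s+D^2S^T(\zeta,Y^s)$, which is thus $\omega$-orthogonal to $DS^Te_i$. This gives
$$\omega(e_i,\nabla_\zeta Y^s)=C^+(\zeta,Y^s,e_i).$$
Likewise $\omega(\nabla_\zeta Y^u,f_i)=-C^-(\zeta,Y^u,f_i)$. Substitute $Y^s=Y-Y^u$ in the first summand. ∎

**Lemma 3.5.** *Let $\zeta=(\xi,\eta)$ be a transversal vector just before a collision. Put $y=\Pi\xi$ and $u=\eta+\frac12K\xi$. Then*
$$C_m(\zeta,\zeta,\zeta)=6\langle n,u\rangle\langle Hy,2\xi-y\rangle-12\langle n,\xi\rangle\langle Hy,u\rangle-2c\,\nabla^3\varrho(y,y,y).$$

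*Proof.* The collision acts by $(x,v)\mapsto(x-\tau p,v+p)$. Here $q=x+\tau v$ lies on the scatterer, $p=2c\,n(q)$, and $\tau=0$ on the reference trajectory. Denote by primes the derivatives along the line $(x,v)+s\zeta$ at $s=0$. Then
$$C_m(\zeta,\zeta,\zeta)=-\langle\tau''p+2\tau'p',\eta+p'\rangle-\langle p'',\xi-\tau'p\rangle .$$
Put $\alpha=\langle v,Hy\rangle$, $b=\langle n,u\rangle$ and $h=\langle y,Hy\rangle$. We have $u=\eta+cHy+\alpha n$ and
$$c\tau'=\langle n,\xi\rangle,\quad q'=y,\quad n'=Hy,\quad c'=-b,\quad q''=\tau''v+2\tau'\eta,$$
$$c\tau''=h+2\tau'(b-\alpha),\quad n''=Hq''+\nabla^3\varrho(y,y,\cdot),\quad c''=-2\langle\eta,n'\rangle-\langle v,n''\rangle .$$
Using also $\langle n,n''\rangle=-|n'|^2$, we find
$$\begin{aligned}
-\tau''\langle p,\eta+p'\rangle&=2c\tau''(b+\alpha),\\
-2\tau'\langle p',\eta+p'\rangle&=-4\tau'b(b+\alpha)-4c\tau'\langle n',\eta+2cn'\rangle,\\
-\langle p'',\xi-\tau'p\rangle&=4b(h-\tau'\alpha)-2\alpha c\tau''-4c\tau'\langle n',2\eta+cn'\rangle-2c\nabla^3\varrho(y,y,y).
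\end{aligned}$$
The sum is $6bh-12\tau'\alpha b-12c\tau'\langle Hy,u\rangle-2c\nabla^3\varrho(y,y,y)$. It remains to insert $\tau'\alpha=\langle y-\xi,Hy\rangle$. ∎

Convexity controls the third derivative, even where the rank of $H$ drops.

**Lemma 3.6.** *There is $L\in L^1(\partial\mathbf Q)$ such that, for unit vectors $\xi_0,\xi\perp v$ and $k=|H^{1/2}\Pi\xi|$,*
$$c\,|\nabla^3\varrho(\Pi\xi_0,\Pi\xi,\Pi\xi)|\lesssim k+L(q)^{3/4}c^{-1/2}k^{3/2}.$$

*Proof.* Let $\lambda_1\ge\dots\ge\lambda_{d-1}$ be the principal curvatures at $q$. Let $\varrho_{ijl}$ be the components of $\nabla^3\varrho$ in the principal directions. We claim that, for $i\le j\le l$,
$$|\varrho_{ijl}|\lesssim\min\big(\lambda_j^{1/2},L\lambda_j^{5/6}\big)\le L^{3/4}\lambda_j^{3/4}. \tag{3.7}$$

A smooth nonnegative function $F$ satisfies Glaeser's inequality $|\nabla F|\lesssim\sqrt F$ locally. Apply it to $\nabla^2\varrho(e,e)$, with $e$ a unit vector in the span of the directions $j,\dots,d-1$, and polarize. This gives the first bound, and settles the case $\lambda_j=0$.

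For the second bound, let $M_j$ be the $j$-th exterior power of $H$, a smooth matrix function on the scatterer. Its operator norm is $\lambda_1\cdots\lambda_j$. Differentiate at $q$ the minor with rows $1,\dots,j$ and columns $1,\dots,j-1,l$. With tangential gradients and $M_0=1$, this gives
$$|\varrho_{ijl}|\lesssim\lambda_j\Big(\frac{|\nabla M_j|}{\|M_j\|}+\frac{|\nabla M_{j-1}|}{\|M_{j-1}\|}\Big).$$
Since $\lambda_j\le\|M_p\|^{1/p}$ for $1\le p\le j$, we may take
$$L=\sum_{p=1}^{d-1}|\nabla M_p|\,\|M_p\|^{\frac1{6p}-1}\,1_{\{M_p\ne0\}}.$$
If $F$ is $C^m$ on a compact interval, then $|F|^{1/m}$ is absolutely continuous, with variation bounded in terms of the interval and $\|F\|_{C^m}$ ([C-J-S(1983)], [G-G(2013)]). Apply this on coordinate lines to the entries of $M_p$, with $m=6p$. As $\nabla F=0$ almost everywhere on $\{F=0\}$, we obtain $L\in L^1$.

Now expand $\nabla^3\varrho(y^0,y,y)$, where $y^0=\Pi\xi_0$ and $y=\Pi\xi$, into terms $\varrho_{ijl}\,y^0_iy_jy_l$ with $j\le l$. Both vectors have length at most $1/c$, and each differs from a unit vector by a multiple of $v$. Consequently
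$$|y^0_iy_l-y^0_ly_i|\lesssim 1/c .$$
If $i\ge l$, use $|y^0_i|\le1/c$. If $i<l$, use $|y^0_iy_l|\lesssim(1+|y_i|)/c$. In either case, with $p$ the median of $i,j,l$, the term is
$$\lesssim c^{-1}|\varrho_{ijl}|(\bar y+\bar y^2),\qquad \bar y=\max_{j'\le p}|y_{j'}|.$$
Since $\lambda_p^{1/2}\bar y\le k$ and $\bar y\le1/c$, the lemma follows from (3.7). ∎

### Proof of Key Lemma 3.2

The first summand in Lemma 3.4 is bounded independently of $T$, and $\operatorname{div}Y^u=\operatorname{div}Y-\operatorname{div}Y^s$. By time reversal, it suffices to bound $\sum_m|\sum_iC_m(Y^s,e_i,f_i)|$. Let $V$ be the stable field of $Y^s$; we may assume $|V(0)|\le1$. Set
$$I_m=[t_m-1,t_m+1]\cap[0,\infty),\qquad \Delta_m^2=1+\int_{I_m}|P|^2dt+\sum_{t_j\in I_m}\gamma_j^2 .$$
The intervals $I_m$ overlap at most $N$ times, and $w$ is nonincreasing and varies by a bounded factor on each of them. Lemma 3.3 and summation by parts give
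$$\sum_mw(t_m)\Delta_m^2\lesssim1+\int_0^\infty w\,dt. \tag{3.8}$$

Fix $m$, drop this index, and put $B_-=B^u(t_m-0)$ and $B_+=B^s(t_m+0)$. Then $G^{-1}=B_-+K+B_+$. Let $\xi_i$ be orthonormal eigenvectors of $G$ with eigenvalues $g_i$. Just before the collision choose
$$e_i=(\xi_i,-(B_++K)\xi_i),\qquad f_i=g_i(\xi_i,B_-\xi_i).$$
The formula of Lemma 3.5 has degree at most one in $u$. Hence $C_m(Y^s,e_i,f_i)=g_iC_m(Y^s,\zeta_i,\zeta_i)$, where $\zeta_i$ has position $\xi_i$ and $u$-coordinate $u_i=\frac12(B_--B_+)\xi_i$.

Write $k_i=|H^{1/2}\Pi\xi_i|$, and let $k_0,u_0$ be the corresponding quantities for $V$. Thus $u_0$ is the mean of the one-sided values of $V'$. The terms not containing $\nabla^3\varrho$ are bounded by a constant times
$$g_i\Big[|u_0|(k_i^2+k_i)+|u_i|\big(k_0k_i+k_0+|V|k_i\big)\Big]. \tag{3.9}$$
From Lemma 2.7, (2.3) and $K,B_\pm\le G^{-1}$ we get
$$|V|\lesssim w,\quad k_0\lesssim wc^{-1/2},\quad g_ik_i^2\le c^{-1},\quad g_ik_i\le\gamma c^{-1/2},\quad g_i^{1/2}|u_i|\le\ell^{-1/2}. \tag{3.10}$$
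We also claim that
$$|u_0|\lesssim w\min(\ell^{-1/2},Z^{1/2}),\qquad g_i|u_i|\lesssim\Delta\min(\ell^{-1/2},Z^{1/2}). \tag{3.11}$$

The derivative $V'$ is constant on each adjacent flight, and each of these contains a time interval of length $\min(\ell,r)$ within $I_m$. The energy bound thus gives $|u_0|\lesssim w\ell^{-1/2}$. It also gives a time in $[t_m,t_m+1]$ at which $|V'|\lesssim w$. By the Cauchy–Schwarz inequality, the jumps $K_jV$ in this interval have total size $\lesssim wZ^{1/2}$. This proves the first half of (3.11).

For the second half, note that $B_-G=P(t_m-0)$ and $B_+G=I-P(t_m+0)$. The same two arguments apply to $P$, which varies by at most $\pi$ on each flight and has jumps $\|K_jG\|\lesssim c_j^{-1/2}\gamma_j$.

The minimum in (3.11) is at most $\Lambda^{1/2}$, and $\ell^{-1/2}\le\Lambda$. Therefore (3.9) is $\lesssim w(\Delta^2+\Lambda/c)$. By Lemma 3.6, (3.10) and Young's inequality, the remaining term is
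$$\lesssim w\big(\gamma c^{-1/2}+L^{3/4}\gamma^{1/2}c^{-5/4}\big)\lesssim w\big(\gamma^2+c^{-1}+Lc^{-5/3}\big).$$
Summing with (3.8), we obtain the majorant
$$1+\int_0^\infty w\,dt+\sum_{t_m>0}w(t_m)\big(\Lambda_m/c_m+L(q_m)c_m^{-5/3}\big).$$
It does not depend on $T$, and it is integrable over $U$ by (2.2) and (2.6). ∎

## 4. Invariant Functions Do Not Jump (Proof of Theorem 1)

Let $\mathcal S^+$ and $\mathcal S^-$ be the sets of points of $U$ with a singular future and a singular past, respectively.

### Cutting off the singularities

For a trajectory with positions $x_t$ and a small $\varepsilon>0$, put
$$h_\varepsilon(t)=\min\Big\{\min_{i\ne j}\max(\varrho_i,\varrho_j)(x_t),\ \ \min_i\max_{t-\sqrt\varepsilon\le s\le t}\varrho_i(x_s)\Big\}.$$
There is a constant $A$ such that $h_\varepsilon<A\varepsilon$ at some time shortly before the first singular collision. This is clear at a corner. At a tangency with $O_i$, follow the last flight backwards for time at most $\sqrt\varepsilon$. Along it $\varrho_i\lesssim\varepsilon$. Either the flight lasts that long, or it begins on another scatterer, and in both cases the claim follows.

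Let $\mathcal B_\varepsilon=\{z\in\mathbf M:h_\varepsilon(0)\le2A\varepsilon\}$. Then
$$\mu\Big(\bigcup_{0\le s\le1}S^s\mathcal B_\varepsilon\Big)\lesssim\varepsilon . \tag{4.1}$$
Indeed, a trajectory that comes within $2A\varepsilon$ of two scatterers at once spends time $\varepsilon$ in a set of measure $O(\varepsilon^2)$, by (2.1). In the remaining case it meets no scatterer other than $O_i$ during the window of length $\sqrt\varepsilon$. There $\varrho_i(x_s)$ is convex with values in $[0,2A\varepsilon]$, so its derivative is $O(\sqrt\varepsilon)$ on the middle half of the window. The trajectory thus spends time $\sqrt\varepsilon/2$ in a set of measure $O(\varepsilon^{3/2})$. Invariance of $\mu$ gives (4.1).

Fix a smooth nondecreasing $\Theta$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. On $U$ define
$$\chi^+_{\varepsilon,T}=\Theta\Big(\frac1{A\varepsilon}\min\Big\{\min_{0\le t\le T}h_\varepsilon(t),\ \operatorname{dist}(x_T,\partial\mathbf Q)\Big\}\Big),$$
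with value $0$ if $S^{[0,T]}z$ is singular. This function vanishes near every point with a singular segment or with a collision at time $T$. It is therefore locally Lipschitz on $U$. It tends to $1$ almost everywhere as $\varepsilon\to0$.

Moving $z$ along $Y^s_T$ moves $x_t$ with speed at most $|V(t)|$. Lemma 2.7 therefore gives
$$|Y^s_T\chi^+_{\varepsilon,T}|\lesssim|Y^s_T|\,(F^+_{\varepsilon,T}+E^+_{\varepsilon,T})\quad\text{a.e.}, \tag{4.2}$$
where, with $\sup\emptyset=0$,
$$F^+_{\varepsilon,T}=\varepsilon^{-1}\sup\{w(t):0\le t\le T,\ S^tz\in\mathcal B_\varepsilon\},\qquad
E^+_{\varepsilon,T}=\varepsilon^{-1}w(T)\,1_{\{\operatorname{dist}(x_T,\partial\mathbf Q)\le2A\varepsilon\}} .$$
By (2.6) and (4.1),
$$\int_UF^+_{\varepsilon,T}\,d\mu\lesssim1,\qquad\int_0^\infty\!\!\int_UE^+_{\varepsilon,T}\,d\mu\,dT\lesssim1 . \tag{4.3}$$
Define $\chi^-$, $F^-$ and $E^-$ by time reversal.

Choose $\varepsilon_j\to0$ so that, for every positive integer $T$, the measures $F^\pm_{\varepsilon_j,T}\,\mu$ converge vaguely on $U$ to measures $\sigma^\pm_T$. If $S^{[0,T]}z$ is regular, then $F^+_{\varepsilon,T}$ vanishes on a fixed neighbourhood of $z$ for all small $\varepsilon$. Thus $\sigma_T^\pm$ is carried by $\mathcal S^\pm$. These measures increase with $T$ and have bounded mass. Their limits $\sigma^\pm$ are therefore finite measures, *still carried by* $\mathcal S^\pm$.

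This order of limits replaces the Ansatz. Key Lemma 3.2 is what allows us to use it.

**Main Lemma 4.4.** *Let $f$ be invariant, with $|f|\le1$. Suppose that $\theta^s,\theta^u\in C_c(U)$ majorize $|Y^s_T|$ and $|Y^u_T|$, respectively, for all large $T$. Then*
$$\Big|\int f\operatorname{div}Y\,d\mu\Big|\lesssim\int\theta^s\,d\sigma^++\int\theta^u\,d\sigma^-,$$
*with a constant independent of $Y$.*

*Proof.* Denote the right-hand side by $\mathcal R$. Put $\delta(T)=\liminf_j\int_U(E^+_{\varepsilon_j,T}+E^-_{\varepsilon_j,T})\,d\mu$. By (4.3) and Fatou's lemma, $\delta(T_k)\to0$ for some sequence $T_k\to\infty$. Fix $T=T_k$ and pass to a subsequence of $(\varepsilon_j)$ realizing $\delta(T)$.

Take $\psi\in C_c^\infty(\operatorname{int}\mathbf M)$ with $|\psi|\le1$. Put $\varphi=\psi\circ S^T$, $\chi^+=\chi^+_{\varepsilon,T}$ and $\chi^-=\chi^-_{\varepsilon',T}$. The field $\varphi\chi^+\chi^-Y^u$ is Lipschitz with compact support, so
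$$\int\chi^-\,Y(\varphi\chi^+)=\int\chi^-\,Y^s(\varphi\chi^+)-\int\varphi\chi^+\big(Y^u\chi^-+\chi^-\operatorname{div}Y^u\big).$$
First let $\varepsilon'\to0$ along the subsequence. Since $\varphi\chi^+$ is Lipschitz on the support of $Y$, the left side tends to $-\int\varphi\chi^+\operatorname{div}Y$. Then let $\varepsilon\to0$. By Key Lemma 3.2 and (4.2),
$$\Big|\int\varphi\operatorname{div}Y^s_T\Big|\lesssim\int|Y^s_T\varphi|+\mathcal R+\|Y\|_\infty\,\delta(T).$$
A stable field has $V'(T)=0$, so $|Y^s_T\varphi|\lesssim\|\nabla\psi\|_\infty\|Y\|_\infty w(T)$. By (2.6) and monotonicity, $\int_Uw(T)\,d\mu\to0$.

Invariance gives $\|\varphi-f\|_1=\|\psi-f\|_1$. Hence $\int|\varphi-f|\,\mathcal D\,d\mu\to0$ as $\psi\to f$ in $L^1$, uniformly in $T$. We conclude that
$$\limsup_k\Big|\int f\operatorname{div}Y^s_{T_k}\Big|\lesssim\mathcal R .$$
Using $\psi\circ S^{-T}$ gives the same bound for $Y^u_{T_k}$. Add the two. ∎

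### The direction of a jump

Let $X=(v,0)$ generate the flow. Write $\mathcal H$ for $(2d-2)$-dimensional Hausdorff measure on $\mathbf M$.

**Lemma 4.5.** *The set $\mathcal S^+$ is countably $(2d-2)$-rectifiable. At $\mathcal H$-almost every point of it, its tangent space contains $X$ and a $(d-1)$-dimensional transversal space $W^+$ on which $\langle\xi,\eta\rangle$ is negative definite. Moreover, $\mathcal H(\mathcal S^+\cap\mathcal S^-)=0$.*

*Proof.* Let $t^*$ be the first singular time of $z$, and choose a rational time $s$ in the last flight before it. Then $S^s$ is a diffeomorphism near $z$, and $S^sz=(q-tv,v)$ with $t=t^*-s$. Here either $q$ lies in a transversal intersection of two scatterer boundaries, or $v$ is tangent to a scatterer at $q$. In both cases $(q,v,t)$ ranges over a manifold of dimension $2d-2$. This proves rectifiability, and by the area formula we may discard the critical values of these parametrizations.

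Let $W^+$ consist of the Jacobi fields that vanish at $t^*$. On it, $\langle J(0),J'(0)\rangle=-\mathcal E_{[0,t^*)}(J)$ is negative definite. At a corner, varying $v$ and $t$ produces $W^+$ and $X$. At a tangency, the derivative of the parametrization takes values in the hyperplane $\langle n,\delta x+t\,\delta v\rangle=0$. At a non-critical point its image is this whole hyperplane, which contains $W^+$ and $X$.

For $\mathcal S^-$ we get a space $W^-$ on which the form is positive definite. No hyperplane contains $X$, $W^+$ and $W^-$. But two rectifiable sets have equal tangent spaces almost everywhere on their intersection. Hence that intersection is null. ∎

### Conclusion of the proof

It suffices to treat an invariant $f$ with $|f|\le1$. We have $Xf=0$, and by (3.1) Main Lemma 4.4 applies with $\theta^s=\theta^u=\text{const}\cdot|Y|$. Therefore $f$ has bounded variation in $U$, and
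$$Df=\vartheta\,\sigma,\qquad\sigma=\sigma^++\sigma^-,$$
for a bounded covector field $\vartheta$.

We use two standard facts [A-F-P(2000), Lemma 3.76 and Theorem 3.77]. The derivative of a $BV$ function gives no mass to $\mathcal H$-null sets. Its restriction to a countably rectifiable hypersurface is normal to that hypersurface. By Lemma 4.5, $Df$ gives no mass to $\mathcal S^+\cap\mathcal S^-$, and $\vartheta$ annihilates $X$ and $W^+$ at $|Df|$-almost every point of $\mathcal S^+$.

Let $z\notin\mathcal S^-$. By (2.4), $B^u_T(z)$ converges as $T\to\infty$. Let $E^u(z)$ be the graph of the limit; on it $\langle\xi,\eta\rangle\ge0$. Take a unit vector $e\in E^u(z)$, a smooth transversal field $Y$ with $Y(z)=e$, and $\delta>0$.

For a non-collision time $-T_0$, the operator $B^u_{T_0}$ is continuous near $z$. Taking $T_0$ large, (2.4) and (3.1) give a neighbourhood of $z$ on which $|Y^s_T|\le\delta$ for all large $T$. Main Lemma 4.4, applied to $Y$ multiplied by test functions, shows that on this neighbourhood
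$$|\vartheta(Y)|\,\sigma\lesssim\delta\,\sigma^++\sigma^- .$$
Now $\sigma$-almost every $z\notin\mathcal S^-$ is a Lebesgue point of $\vartheta$ at which $\sigma^-$ has density zero with respect to $\sigma$. At such a point $|\vartheta(z)(e)|\lesssim\delta$ for every $\delta$. Thus $\vartheta(z)$ annihilates $E^u(z)$.

Since $X$, $W^+$ and $E^u$ span the tangent space, $Df$ vanishes on $\mathcal S^+\setminus\mathcal S^-$. By time reversal it vanishes on $\mathcal S^-\setminus\mathcal S^+$. Hence $Df=0$, and $f$ is almost everywhere constant on $U$. ∎

## 5. Filling in the Scatterers (Proof of Theorem 2)

We need a fact about tables with flat walls only. For irrational triangles it follows from the theorem of [O(2026)]. We need other polygons and polytopes, so we include a proof, with no claim of priority for this step. Its energy identity is a flat relative of the one in [G-K(1980)].

**Proposition 5.1.** *Let $\mathbf P$ be a convex polytope, or a polygon with connected interior in the plane or in a flat cylinder or torus, possibly overlapping itself. Every bounded invariant function of the billiard in $\mathbf P$ depends only on the velocity.*

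*Proof.* Extend $f$ homogeneously to speeds $1\le|v|\le2$, and by zero to other speeds. Let $\Sigma$ be the union of the faces of codimension two. Distances are intrinsic.

*The identity.* Call a bounded function $u$ *admissible* if it is supported in $1\le|v|\le2$, is uniformly Lipschitz in $x$, vanishes near $\Sigma$, and is invariant under the reflection of $v$ on each wall. Let $\hat u(x,\eta)$ be its unitary Fourier transform in $v$, and let $\pi_\eta$ be the projection onto $\eta^\perp$. Put
$$Xu=v\cdot\nabla_xu,\qquad\widehat{\mathcal Au}=i\frac{\eta}{|\eta|}\cdot\nabla_x\hat u,\qquad \mathcal Nu=|\eta|^{-1/2}\pi_\eta\nabla_x\hat u .$$
For admissible $u$ and $g$, with real $L^2$ inner products,
$$\langle\mathcal Nu,\mathcal Ng\rangle=-\langle\mathcal Au,Xg\rangle-\langle Xu,\mathcal Ag\rangle . \tag{5.2}$$

To verify this we may assume smoothness in $x$, after reflecting across the walls and mollifying. We have $\widehat{Xu}=i\sum_l\partial_{\eta_l}\partial_{x_l}\hat u$. In $\langle Xu,\mathcal Ag\rangle$, interchange the two $x$-derivatives by integration by parts. The boundary integrand on a wall is odd under the reflection of $\eta$, so it contributes nothing. The two products then add up to
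$$\operatorname{Re}\sum_{j,l}\iint\frac{\eta_j}{|\eta|}\,\partial_{\eta_l}\big(\overline{\partial_{x_j}\hat u}\;\partial_{x_l}\hat g\big)\,d\eta\,dx .$$
Integration by parts in $\eta$ gives (5.2).

*Finite energy.* For a suitable $C_0$, a ball of radius $\varepsilon$ centred at distance at least $C_0\varepsilon$ from $\Sigma$ meets at most one wall. There we extend $f$ across the wall by reflecting both $x$ and $v$, and convolve in $x$ with a radial mollifier of radius $\varepsilon$. The result $f_\varepsilon$ satisfies
$$Xf_\varepsilon=0,\qquad|\nabla_xf_\varepsilon|\lesssim1/\varepsilon,\qquad\varepsilon\|\nabla_xf_\varepsilon\|_2\to0 .$$
The last property is the $L^2$-continuity of translations.

The function $u_\varepsilon=\Theta\big(\operatorname{dist}(x,\Sigma)/(C_0\varepsilon)\big)f_\varepsilon$ is admissible. Its derivative $Xu_\varepsilon$ is $O(1/\varepsilon)$ and is supported over a set of volume $O(\varepsilon^2)$. For each $x$ we have $\|\mathcal Au\|_{L^2_v}\le\|\nabla_xu\|_{L^2_v}$. Thus (5.2) gives $\|\mathcal Nu_\varepsilon\|_2\lesssim1$.

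It follows that $\mathcal Nf\in L^2$, also in the charts obtained by reflecting across a wall. In these charts mollification commutes with $\mathcal N$, so
$$1_{\{\operatorname{dist}(x,\Sigma)>2C_0\varepsilon\}}\,\mathcal Nu_\varepsilon\to\mathcal Nf\quad\text{strongly in }L^2. \tag{5.3}$$

*Zero energy.* Choose $\delta=\delta(\varepsilon)\ge\varepsilon$ tending to zero so slowly that $\varepsilon\|\nabla_xf_\varepsilon\|_2=o(\sqrt\delta)$. Put $T=\delta/\varepsilon$ and
$$m(x,v)=\inf_t\Big(\frac{\operatorname{dist}(x_t,\Sigma)}{2C_0\varepsilon}+\frac{|t|}T\Big),$$
where $t$ runs in both directions up to the first hit of $\Sigma$.

This function is continuous: near an orbit that hits $\Sigma$ at time $t^*$, times beyond $t^*$ contribute at least $|t^*|/T$. For fixed $v$, the singular initial positions lie in countably many hyperplanes. Off them, translating $x$ translates the unfolded orbit. Hence $\min(m,2)$ is $O(1/\varepsilon)$-Lipschitz in $x$. Clearly $|Xm|\le1/T$. As in (4.1), the set $\{m<2\}$ has measure $\lesssim\varepsilon T=\delta$.

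The function $g_\varepsilon=\Theta(m)f_\varepsilon$ is therefore admissible and tends to $f$ in $L^2$. It satisfies
$$\|Xg_\varepsilon\|_2\lesssim\varepsilon/\sqrt\delta,\qquad\|\nabla_xg_\varepsilon\|_2\lesssim\sqrt\delta/\varepsilon . \tag{5.4}$$
By (5.2), $\mathcal Ng_\varepsilon$ is bounded in $L^2$, so it converges weakly to $\mathcal Nf$. Moreover, $g_\varepsilon$ vanishes within $2C_0\varepsilon$ of $\Sigma$, so $\langle Xu_\varepsilon,\mathcal Ag_\varepsilon\rangle=0$. Now (5.2)–(5.4) give
$$\|\mathcal Nf\|_2^2=\lim\langle\mathcal Nu_\varepsilon,\mathcal Ng_\varepsilon\rangle\le\limsup\|\nabla_xf_\varepsilon\|_2\,\|Xg_\varepsilon\|_2=0 .$$

For $\phi\in C_c^\infty(\operatorname{int}\mathbf P)$, consider the smooth vector field $\eta\mapsto\int\hat f(x,\eta)\nabla\phi(x)\,dx$. It is parallel to $\eta$ because $\mathcal Nf=0$, and divergence-free because $Xf=0$. Such a field is homogeneous of degree $1-d$. Being bounded near the origin, it vanishes. Thus $\nabla_xf=0$. ∎

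### Proof of Theorem 2

Let $f$ be a bounded invariant function. By the Corollary, $f$ has a single value $f_\Gamma$ on almost all trajectories that hit a given connected, positively curved piece $\Gamma$ of $\partial\mathbf Q$.

We enlarge $\mathbf Q$ to a flat-walled table $\mathbf P$. In case (b), put the removed bodies back. In case (a), divide each of the finitely many curved arcs into finitely many short subarcs. Along each subarc glue to $\mathbf Q$ the cap between the subarc and its chord, without identifying any overlaps. This gives a polygon.

Extend $f$ to $\mathbf P$ by the constant $f_\Gamma$ over each region attached along $\Gamma$. Almost every trajectory of $\mathbf P$ consists of pieces of trajectories of $\mathbf Q$, separated by passages through the added regions. A piece that begins or ends on $\Gamma$ carries the value $f_\Gamma$. The extension is therefore invariant for the billiard in $\mathbf P$.

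By Proposition 5.1 the extension depends only on $v$. Over an added region it is independent of $v$, so it is constant. ∎

**Remark 5.5.** The planar tables of [Ch-Sim(2010)] have piecewise $C^3$ boundaries whose curvature vanishes on finitely many segments and points; they need not satisfy (A). Theorem 1 of that paper gives local ergodicity at sufficient points whose orbits meet at most one singularity, and the collisions on all other orbits form a countable set. Hence $f$ again has a single value on each curved arc. The proof above then applies unchanged, and every non-polygonal table of their class is ergodic.

### Concluding remark

Theorem 1 places no restriction on the rank of the curvature, but it does exclude cusps. Theorem 2 uses that each wall piece is either flat or positively curved. For $d\ge3$ and walls of intermediate rank, Theorem 1 yields ergodicity once the sufficient points are shown to form a connected set of full measure. We do not decide here when that is the case.
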